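\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ob}{\mathcal{O}b}
\newcommand{\mgn}{\cM_{g,n}}
\newcommand{\virt}{^{\mathrm{vir}}}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\red}{_{\mathrm{red}}}
\newcommand{\even}{^{\mathrm{ev}}}
\newcommand{\sqe}{\sqrt{e}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\sq}{sq}
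\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\rank}{rank}

\title[Localized virtual cycles of surfaces]{Localized virtual cycles of surfaces and square roots of the differential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A holomorphic two-form on a surface localizes the virtual cycle of the moduli of stable maps to the maps into a canonical curve. We determine this localized cycle in the Chow group, in all genera and all positive degrees. For a smooth canonical curve it is a power of $-1/4$ times the signed virtual cycle of a proper moduli space of maps equipped with a square root of their differential. For any canonical divisor of a minimal surface of general type, even a non-reduced one, it is the limit of these cycles along a smoothing of the divisor.
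\end{abstract}
\maketitle

\section{Introduction}

Gromov-Witten invariants (GW-invariants) are integrals over the virtual cycle of the moduli of stable maps, and most methods for computing them begin by moving this cycle to a smaller space. A holomorphic two-form $\theta$ on the target provides one such method. It was found by Lee and Parker \cite{LP1} and was given an algebraic form by Kiem and Li \cite{KL,KL2}. The form induces a cosection of the obstruction sheaf, and the virtual cycle lifts to a \emph{localized virtual cycle} on the zero locus of the cosection. For a surface and a nonzero curve class, this locus consists of the maps into the canonical curve $D=(\theta=0)$. The basic example is the total space of a theta characteristic $L$ on a smooth curve $D$, with its standard two-form.

The localization theorem says where the cycle lives, but not what it is. Kiem and Li identified the cycle when $R^1\pi_*f^*L$ is locally free, $(\pi,f)$ being the universal map to $D$ \cite[\S3.5]{KL}. This covers \'etale covers, maps of degree one, and the case $D=\PP^1$. For any smooth $D$, Lee and Parker expressed its homology class by the Euler class of an analytically defined real bundle \cite{LP2}. Other work concerns the numerical invariants. The formulas of Maulik and Pandharipande \cite{MP} in degrees one and two are proved in \cite{KL,KL3,Lee1}. Lee \cite{Lee2} conjectured that the stationary invariants are the spin Hurwitz numbers of \cite{EOP} with completed cycles, and Giacchetto, Kramer, Lewa\'nski and Sauvaget proved this for $\PP^1$ \cite{GKLS}. For a singular canonical curve of a minimal surface of general type, Kiem and Li conjectured that the invariants are those of a smooth spin curve, and announced a proof when the curve is reduced \cite[Conjecture 1.2]{KL}.

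In this paper we determine the localized cycle itself, as a class in the Chow group of the moduli of stable maps.

We first let $D$ be a smooth projective curve of genus $h$ with a theta characteristic $L$. It costs nothing to allow higher dimensional targets. So we let $p:Y\to D$ be a morphism from a smooth projective variety, the main case being $Y=D$, and we let $X$ be the total space of $p^*L$, with the pullback of the standard two-form. For a stable map $f:C\to Y$, the differential of $p\circ f$ is a homomorphism $q:(f^*p^*L)^{2}\to\omega_C$. A \emph{square root} of $q$ is a spin structure $\kappa$ on $C$, possibly twisted at the nodes, together with a homomorphism
\[
\varphi:f^*p^*L\lra\kappa,\qquad \varphi^2=q .
\]
If $C$ is smooth, a square root exists exactly when all ramification indices of $p\circ f$ are odd. We shall show that the stable maps with a square root form a proper Deligne-Mumford stack $\Sq_{g,n}(Y,\beta)$, which has a virtual cycle. It is the disjoint union of two parts $\Sq^\pm_{g,n}(Y,\beta)$, according to the sign $(-1)^{h^0(\kappa)}$. We let $\epsilon$ be the morphism that forgets the root.

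\begin{theo}\label{thm1}
Let $\beta\in H_2(Y,\ZZ)$ have degree $d>0$ over $D$, and let $r=g-1-d(h-1)$. Then in the rational Chow group of $\mgn(Y,\beta)$,
\[
[\mgn(X,\beta)]\virt\loc=\Bigl(-\frac14\Bigr)^{r}\,\epsilon_*\Bigl([\Sq^+_{g,n}(Y,\beta)]\virt-[\Sq^-_{g,n}(Y,\beta)]\virt\Bigr).
\]
\end{theo}

For $Y=D$ and $r=n=0$ this is the signed count of \'etale covers in \cite{LP1} and \cite[Theorem 1.3]{KL}. For $r>0$ it also sharpens the localization theorem, since it confines the cycle to the maps whose differential is a square.

Our second theorem removes the smoothness of the canonical curve. A nonzero effective divisor is \emph{numerically connected} if $D_1\cdot D_2>0$ whenever it is written as a sum of nonzero effective divisors $D_1$ and $D_2$. Every canonical divisor of a minimal surface of general type has this property \cite{Bo}.

\begin{theo}\label{thm2}
Let $\theta$ be a two-form on a smooth quasi-projective surface $S$ whose divisor $D$ is proper and numerically connected. Then there is a flat projective family of curves $D_t$ with theta characteristics $L_t$ over a smooth pointed curve, such that $(D_0,L_0)=(D,K_S|_D)$, the curve $D_t$ is smooth for $t\ne0$, and the following holds for all $g$, $n$ and $\beta\neq0$. The cycle $[\mgn(S,\beta)]\virt\loc$ vanishes unless $\beta=d[D]$ with $d>0$. In that case, with $r=g-1-dD^2$,
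\[
[\mgn(S,\beta)]\virt\loc=\Bigl(-\frac14\Bigr)^{r}\lim_{t\to0}\,\epsilon_*\Bigl([\Sq^+_{g,n}(D_t,d)]\virt-[\Sq^-_{g,n}(D_t,d)]\virt\Bigr).
\]
Both statements hold in the rational Chow group of the moduli of stable maps to $D$, and the limit is the specialization of cycle classes.
\end{theo}

Integrating descendant classes over the two sides gives the equality of GW-invariants conjectured in \cite{KL}; see section 5.

The paper is organized as follows. In section 2, we write the localized cycle of $X$ as the square root Euler class of an orthogonal bundle. The bundle is modeled on constructions of Mumford \cite{Mu} and of Polishchuk and Vaintrob \cite{PV}, and it is an algebraic counterpart of the real bundle in \cite{LP2}. The link between cosections and square root Euler classes is due to Oh and Thomas \cite{OT}; see also \cite{KP,KP2}. We then localize this class a second time, using reflections that exist only \'etale locally. This step resembles the vanishing of Witten's class in the Ramond sector \cite{Po}.

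In section 3, we construct $\Sq_{g,n}(Y,\beta)$. Without the datum $\varphi$, stable maps from spin curves were studied in \cite{JKV}. On a smooth universal family, the second localization reduces Theorem \ref{thm1} to the computation of a single multiplicity.

In section 4, we prove Theorem \ref{thm2}. We follow the suggestion in \cite{KL} to deform a neighborhood of $D$ instead of $S$. We show that the formal neighborhood can always be deformed until the canonical curve is smooth, and that the localized cycle specializes in such deformations.

Chow groups have rational coefficients. Our stacks have separated diagonal, but they need not be separated. Domains of stable maps are connected, and localized cycles are those of \cite{KL2}.

\section{Localized virtual cycles as square root Euler classes}

\subsection{Square root Euler classes}

Let $V$ be an orthogonal bundle of rank $2m$ on a Deligne-Mumford stack $B$ of finite type, and let $\varpi:OG(V)\to B$ be its bundle of Lagrangian, that is maximal isotropic, subspaces $\Lambda$. An \emph{orientation} is a locally constant function $\sgn:OG(V)\to\{\pm1\}$ such that
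\[
\sgn(\Lambda)\sgn(\Lambda')=(-1)^{m-\dim(\Lambda\cap\Lambda')}
\]
on each fiber. We orient $E\oplus E^\vee$ by $\sgn(E)=1$. For an isotropic subbundle $N\subset V$, we orient $N^\perp/N$ by $\sgn(\Lambda/N)=\sgn(\Lambda)$.

The class $\sqe(V)$ of Edidin and Graham \cite{EG} equals $\sgn(\Lambda)e(\Lambda)$ whenever $V$ has a Lagrangian subbundle $\Lambda$. Since the fibers of $\varpi$ have Euler number $2^m$, it is given by
\begin{equation}\label{eg}
\sqe(V)\cap\alpha=2^{-m}\varpi_*\bigl(\sgn\cdot\, e(\Lambda)\,e(T_\varpi)\cap\varpi^*\alpha\bigr).
\end{equation}
We take this formula as the definition when $B$ is not quasi-projective.

For quasi-projective $B$ and an isotropic section $v$ with zero locus $Z(v)$, there is a localized class $\sqe(V,v):A_*B\to A_{*-m}Z(v)$. We use three of its properties, taken from \cite[\S3.2]{OT} and \cite[Lemmas 4.4, 4.5 and \S5]{KP}.
\begin{itemize}
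\item[(E1)] It commutes with proper pushforwards, flat pullbacks and Gysin maps.
\item[(E2)] Let $N\subset V$ be an isotropic subbundle orthogonal to $v$, and let $\bar v$ be the image of $v$ in $N^\perp/N$. Then $\sqe(V,v)=e(N,v|_{Z(\bar v)})\circ\sqe(N^\perp/N,\bar v)$.
\item[(E3)] Let $\Lambda\subset V$ be a Lagrangian subbundle of sign $(-1)^m$, and let $s$ be the image of $v$ in $E=V/\Lambda$. On $Z(s)$, the section $v$ is a section $\sigma$ of $\Lambda=E^\vee$. Then $\sqe(V,v)[B]=0^!_{E,\sigma}[C_{Z(s)/B}]$, where $0^!_{E,\sigma}$ is the localized Gysin map of \cite{KL2}.
\end{itemize}

\subsection{Localization by reflections}

An isometry of determinant $-1$ forces $\sqe(V)$ to vanish. The next lemma shows that it is enough to have such isometries locally, provided they belong to an \'etale group.

\begin{lemm}\label{reflect}
Let $B$ be of pure dimension $b$, and let $G\to B$ be a separated \'etale group space of finite type acting on the oriented bundle $V$ by isometries. Let $B\even\subset B$ be the closed locus where the fiber of $G$ acts with determinant one. Then there is a canonical class
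\[
\sqe(V,G)\in A_{b-m}(B\even)
\]
whose image in $A_*B$ is $\sqe(V)\cap[B]$. It commutes with smooth pullback and changes sign with the orientation.
\end{lemm}

\begin{proof}
We let $G$ act on $B\times\{\pm1\}$ through the determinant and form the Deligne-Mumford stack
\[
\tilde B=[(B\times\{\pm1\})/G].
\]
The bundle $V$, with its two orientations on the two sheets, descends to an oriented bundle $\tilde V$ on $\tilde B$. Exchanging the sheets defines an involution $\iota$ of $\tilde B$ that reverses the orientation. By \eqref{eg}, $\iota^*$ changes the sign of $\sqe(\tilde V)\cap[\tilde B]$.

The group $A_*\tilde B$ is generated by the integral closed substacks, modulo the divisors of rational functions on them \cite[Theorem 2.1.12]{Kr}. Let $z$ be a cycle representing $\sqe(\tilde V)\cap[\tilde B]$. Then $z^-=\frac12(z-\iota^*z)$ represents the same class.

Over a point outside $B\even$, the group $G$ exchanges the two sheets, so the fiber of $\tilde B$ is a gerbe. Hence if $W\subset\tilde B$ is integral and its generic point does not lie over $B\even$, then $\iota$ preserves $W$ and fixes every rational function on $W$. The first fact shows that $z^-$ is supported over $B\even$. The second shows that changing $z$ by a rational equivalence changes $z^-$ by a rational equivalence supported over $B\even$. We define $\sqe(V,G)$ to be the pullback of $z^-$ by the \'etale morphism $B\times\{1\}\to\tilde B$. The stated properties follow from the construction.
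\end{proof}

\subsection{The orthogonal bundle}\label{orth}

\begin{defi}
An admissible family over $B$ consists of a family $\pi:C\to B$ of connected nodal curves of genus $g$, a line bundle $\cL$ of degree $g-1-r$, and a homomorphism $q:\cL^2\to\omega=\omega_{C/B}$. We require that on each geometric fiber $q$ is not identically zero, and that $\cL$ has degree at most zero on every irreducible component on which $q$ vanishes identically.
\end{defi}

The universal curve of $\mgn(Y,\beta)$ with $\cL=f^*p^*L$ is admissible, because $d>0$. We put $\cL'=\omega\otimes\cL^{-1}$ and $\cR=\omega\otimes\cL^{-2}$. Thus $q$ is a section of $\cR$, which has degree $2r$; we denote its zero scheme by $R\subset C$. On each geometric fiber,
\begin{equation}\label{inj}
s\in H^0(\cL^j),\quad j\geq1,\quad qs=0\qquad\Longrightarrow\qquad s=0 .
\end{equation}
Indeed, $s$ vanishes on the components where $q$ is nonzero. On any other component it vanishes as soon as it has a zero, and the fiber is connected.

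We place $\cL$ and $\cL'$ in degrees $-1$ and $0$ and define
\[
F=R\pi_*[\cL\overset{q}{\lra}\cL'].
\]
On each fiber, $H^{-1}$ vanishes by \eqref{inj} and $H^1$ vanishes by Serre duality. Hence $F$ is a vector bundle of rank $2r$, and its formation commutes with base change.

We next choose a relative effective Cartier divisor $A\subset C$, which may pass through nodes, such that $H^1(\cL(A))=H^1(\cL'(A))=0$ on the fibers. It exists \'etale locally on $B$. If $B$ and $C$ are projective, a general hypersurface section of large degree will do. We let $\Res:\pi_*(\omega(2A)/\omega)\to R^1\pi_*\omega=\cO_B$ be the connecting map; it kills global sections of $\omega(2A)$. We put
\[
E_0=\pi_*\cL(A),\qquad E_1=\pi_*(\cL(A)/\cL).
\]
Then $F$ is the bundle of pairs $(a,\psi)\in E_1\oplus\pi_*\cL'(A)$ for which $\psi-qa$ has no pole along $A$, modulo the pairs $(s,qs)$ with $s\in E_0$. Lifting $a$ and $a'$ to the formal neighborhood of $A$, we define
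\begin{equation}\label{form}
\langle(a,\psi),(a',\psi')\rangle=\Res(a\psi'+a'\psi-qaa').
\end{equation}
This does not depend on the lifts, and for $(a',\psi')=(s,qs)$ it equals $\Res(s\psi)=0$. It is unchanged when $A$ is enlarged. So it is a canonical symmetric form on $F$.

\begin{lemm}\label{orient}
The form \eqref{form} is nondegenerate. If $\Lambda_0$ denotes the image of $H^0(\cL')$ in a fiber of $F$, then
\begin{equation}\label{sign}
\sgn(\Lambda)=(-1)^{h^0(\cL)+\dim(\Lambda\cap\Lambda_0)}
\end{equation}
is an orientation of $F$.
\end{lemm}

\begin{proof}
Let $V$ be the quotient of $\pi_*\bigl(\cL(A)/\cL(-A)\oplus\cL'|_A\bigr)$ by the pairs $(c,-qc)$ with $c\in\pi_*\cL|_A$. We give it the form
\[
\langle(a,b),(a',b')\rangle=\Res(qaa'+ab'+a'b).
\]
The subbundle $\Lambda_A=\pi_*\cL'|_A$ is isotropic, and the form identifies it with the dual of $V/\Lambda_A=E_1$. So $V$ is an orthogonal bundle. We orient it by $\sgn(\Lambda_A)=(-1)^{\rank E_1}$.

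The map $(a,\psi)\mapsto(a,\psi-qa)$ from the bundle of pairs to $V$ preserves the forms. It is injective on fibers, since $H^0(\cL'(-A))=0$. It embeds $E_0$ as an isotropic subbundle, and by counting ranks its image is $E_0^\perp$. Therefore
\begin{equation}\label{reduce}
F\cong E_0^\perp/E_0 .
\end{equation}
For a Lagrangian subspace $\Lambda=\tilde\Lambda/E_0$ of a fiber, the induced sign is $(-1)^{\dim(\tilde\Lambda\cap\Lambda_A)}$. In that fiber $E_0\cap\Lambda_A=H^0(\cL)$, and $E_0^\perp\cap\Lambda_A=H^0(\cL')$ consists of the pairs with $a=0$. So the induced sign is \eqref{sign}.
\end{proof}

Suppose that $q=q_1q_2$, where $q_i$ is a section of $\cR_i$ and $\cR_1\otimes\cR_2=\cR$. The sheaves $F_i=R^0\pi_*[\cL\to\cL\otimes\cR_i]$ map to $F$, and their images are orthogonal, because
\begin{equation}\label{perp}
\langle(a,q_2\psi_1),(a',q_1\psi_2)\rangle=\Res\bigl(\psi_1\psi_2-(\psi_1-q_1a)(\psi_2-q_2a')\bigr)=0 .
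\end{equation}
In particular, a decomposition $R=R_1\sqcup R_2$ into open and closed parts gives such a factorization: $(\cR_i,q_i)$ is $(\cR,q)$ near $R_i$ and is $(\cO,1)$ away from $R_i$. Since locally one of the $q_i$ is a unit, we obtain an orthogonal decomposition $F=F_1\oplus F_2$ with $\rank F_i=\deg\cR_i$.

We call a connected component of a geometric fiber of $R$ a \emph{cluster}. Its \emph{length} is the degree of the corresponding line bundle $\cR_i$.

By the above, the direct image of the constant sheaf $\{\pm1\}$ under the proper morphism $R\to B$ acts on $F$ by isometries. We let $G$ be its quotient by the kernel of the action. It is a constructible \'etale sheaf, hence an \'etale group space of finite type. By proper base change, its stalk consists of one sign for each cluster of positive length. So $G\to O(F)$ is unramified and injective on geometric points. It is thus a monomorphism, and $G$ is separated. Lemma \ref{reflect} applies to $(F,G)$, and
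\[
B\even=\{b\in B\mid\text{every cluster over $b$ has even length}\}.
\]

\subsection{The localized virtual cycle}

\begin{prop}\label{euler}
In the situation of Theorem \ref{thm1},
\[
[\mgn(X,\beta)]\virt\loc=\sqe(F)\cap[\mgn(Y,\beta)]\virt .
\]
\end{prop}

\begin{proof}
A stable map to $X$ is a stable map to $Y$ with a section $s\in H^0(\cL)$. The sequence $0\to p^*L\to T_X\to T_Y\to0$ on $X$ gives compatible obstruction theories for $\mgn(X,\beta)\to\mgn(Y,\beta)$, with relative tangent complex $R\pi_*\cL$. In local coordinates $\theta=\xi\,d\xi\wedge dz$. Hence the cosection restricted to $H^1(\cL)$ is the Serre pairing with $qs$. By \eqref{inj}, both the cosection and this restriction vanish exactly where $s=0$.

By the virtual pullback formula of \cite[\S2.2]{CKL}, the localized cycle is the image of $[\mgn(Y,\beta)]\virt$ under the cosection localized virtual pullback. This operation passes to the relative normal cone and then applies the localized Gysin map. It commutes with proper pushforward, so it suffices to evaluate it on $[B]$, for $B$ a projective variety mapping to $\mgn(Y,\beta)$.

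We choose $A$ globally over $B$. Let $W$ be the total space of $E_0$, and let $v$ be the tautological section of $E_0\subset V$ on $W$. The space of sections $s$ is the zero locus $Z\subset W$ of the image of $v$ in $E_1$. On $Z$ we have $v=(s,0)=(0,qs)\in\Lambda_A=E_1^\vee$, which is the cosection $\sigma$. By (E3), (E2) and \eqref{reduce}, the localized pullback of $[B]$ is
\[
0^!_{E_1,\sigma}[C_{Z/W}]=\sqe(V,v)[W]=\sqe(F)\cap[B].\qedhere
\]
\end{proof}

\section{Square roots of the differential}

\subsection{The moduli space and its virtual cycle}

A \emph{spin structure} on a nodal curve $C$ consists of a balanced twisted curve $\tilde C\to C$ with stack structure only at nodes, a line bundle $\kappa$ on whose fibers the stabilizers act faithfully, and an isomorphism $\kappa^2\cong\omega$. For a family over $B$, the stack $B^{\mathrm{spin}}$ of spin structures is flat, proper and quasi-finite over $B$ \cite{AJ}. (The case of prestable curves follows by adding markings locally.) The parity of $h^0(\kappa)$ is locally constant, by the argument of \cite{Mu}.

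For an admissible family, we let $\epsilon:\Sq(B)\to B$ be the stack of spin structures together with a section $\varphi$ of $\kappa\otimes\cL^{-1}$ satisfying $\varphi^2=q$.

\begin{lemm}
The morphism $\Sq(B)\to B^{\mathrm{spin}}$ is finite. It has a perfect obstruction theory of relative dimension $-r$, compatible with base change, whose tangent complex is
\[
R\pi_*[\kappa\otimes\cL^{-1}\overset{2\varphi}{\lra}\cR],
\]
the two sheaves being in degrees $0$ and $1$.
\end{lemm}

\begin{proof}
The morphism is affine and of finite type. Over a discrete valuation ring with parameter $t$, we write a root on the generic fiber as $t^{-j}\varphi_0$, with $\varphi_0$ regular and nonzero on the special fiber. As that fiber is reduced, $\varphi_0^2=t^{2j}q$ forces $j\leq0$. So the morphism is proper.

The stack $\Sq(B)$ parameterizes sections of the double cover $(\varphi^2=q)$ of $\tilde C$, which is a flat Cartier divisor in the total space of $\kappa\otimes\cL^{-1}$. The displayed complex is the one given by the canonical obstruction theory of a moduli of sections \cite{We}. On a fiber, its $H^2$ is dual to the kernel of $\varphi$ on $H^0(\cL^2)$, which is zero by \eqref{inj}. Its rank is $\chi(\kappa\otimes\cL^{-1})-\chi(\cR)=(r+1-g)-(2r+1-g)=-r$.
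\end{proof}

We let $\epsilon^!$ be the flat pullback to $B^{\mathrm{spin}}$ followed by the virtual pullback \cite{Ma}, and we put
\[
\sq(\alpha)=\epsilon_*\bigl((-1)^{h^0(\kappa)}\epsilon^!\alpha\bigr).
\]
By \cite[\S4]{Ma}, this operator commutes with proper pushforwards, flat pullbacks and Gysin maps. The space and the cycle in the introduction are
\[
\Sq_{g,n}(Y,\beta)=\Sq(\mgn(Y,\beta)),\qquad[\Sq_{g,n}(Y,\beta)]\virt=\epsilon^![\mgn(Y,\beta)]\virt .
\]

\subsection{A universal family}

Let $\cH$ be the Hilbert scheme of connected nodal curves $C$ of genus $g$ and of fixed degree in a projective space, with $H^1(\cO_C(1))=0$. It is smooth over the stack of nodal curves, so it is smooth and the smooth curves are dense in it. We let $U$ be a quasi-compact open substack of the stack of admissible triples $(C,\cL,q)$ with $C\in\cH$. Admissibility is an open condition, because a component on which $q$ vanishes specializes to a union of such components. The automorphism groups are $\{\pm1\}$, so $U$ is Deligne-Mumford.

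\begin{lemm}\label{dim}
\textup{(1)} $U$ is smooth over $\cH$ of relative dimension $2r$.

\textup{(2)} The fibers of $U\even\to\cH$ have dimension at most $r$.

\textup{(3)} The image of $\Sq(U)$ lies in $U\even$.
\end{lemm}

\begin{proof}
(1) Passing from $(\cL,q)$ to $(\cR,q)$ is \'etale. Deformations of $(\cR,q)$ are governed by the complex $[\cO\to\cR]$ in degrees $-1$ and $0$. Its $H^{-1}$ is zero. Its $H^1$ is dual to the kernel of $q$ on $H^0(\cL^2)$, which is zero by \eqref{inj}. Its Euler characteristic is $2r$.

(2) We fix $C$. We also fix the union $C_0$ of the components on which $q$ vanishes, the multidegree, and all vanishing orders; there are finitely many possibilities. Let $C_1$ be the union of the other components. The pair $(\cR,q)$ is determined by the Cartier divisor of $q$ on $C_1$, and by the line bundle $\cR|_{C_0}$ with its gluing at $C_0\cap C_1$. We count the parameters one cluster at a time.

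A cluster at a smooth point has one parameter, its position. Its length is even and positive, so it is at least $2$.

A cluster at a node of $C_1$ has ideal $(x^a+cy^b)$ with $a,b\geq1$. It has one parameter $c$, and its length is $a+b\geq2$.

Any other cluster is supported on a connected component $\Gamma$ of $C_0$. Say $\Gamma$ has arithmetic genus $k$ and meets $C_1$ in $m\geq1$ points. Line bundles on $\Gamma$ framed at these points depend on $k+m-1$ parameters. We have $\deg\cR|_\Gamma\geq2k-2+m$, and $q|_{C_1}$ vanishes at the $m$ points. So the length is at least $2(k+m-1)$.

In each case the number of parameters is at most half the length, and the lengths add up to $2r$.

(3) For a given cluster, we form the line bundle on $\tilde C$ that is $\kappa\otimes\cL^{-1}$ near the cluster and is trivialized by $\varphi$ away from it. Its degree is half the length. This degree is an integer, because the two branches at a twisted node contribute the same fractional part, $0$ or $\frac12$.
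\end{proof}

\begin{prop}\label{universal}
We have $\sqe(F)\cap[U]=(-\frac14)^r\sq[U]$.
\end{prop}

\begin{proof}
By Lemmas \ref{reflect} and \ref{dim}(3), both sides lift to classes of dimension $\dim\cH+r$ on $U\even$. By Lemma \ref{dim}(2), no component of $U\even$ has larger dimension, and the part over singular curves has smaller dimension. So it suffices to compare coefficients at the generic points of $U\even$ over smooth curves.

Over smooth curves, $U$ is \'etale over the relative symmetric power of degree $2r$. A square root is the same as an effective divisor $R'$ with $2R'=R$, and then $\kappa=\cL(R')$. The doubling map of symmetric powers is a closed embedding. Hence here $\Sq(U)=U\even$ is smooth of codimension $r$, its virtual cycle is its fundamental cycle, and the coefficient of $\sq[U]$ is $(-1)^{h^0(\kappa)}$.

At such a point $F=H^0(\cL'/\cL)$. By \eqref{perp} with $q_1=q_2=\varphi$, the subspace $\Lambda_\varphi=H^0(\kappa/\cL)$ is Lagrangian. Its intersection with $\Lambda_0=H^0(\cL')/H^0(\cL)$ is $H^0(\kappa)/H^0(\cL)$. By \eqref{sign},
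\[
\sgn(\Lambda_\varphi)=(-1)^{h^0(\kappa)} .
\]
It remains to show that the coefficient of $\sqe(F,G)$ is $(-\frac14)^r\sgn(\Lambda_\varphi)$.

At a general point, $R'$ is reduced. In an \'etale neighborhood, $R$ is then a disjoint union of double covers $R_j=(z^2=t_j)$, $1\leq j\leq r$, and $(t_1,\dots,t_r)$ is a smooth morphism to $\bA^r$. Taking $A$ disjoint from $R$ and $a=\psi/q$ in \eqref{form}, we find that $F=\pi_*\cL'|_R$ with the form $-\Res_R(\psi\psi'/q)$. After trivializing $\cL'$, the form on $\cO_{R_j}$ sends $(x,y)$ to the coefficient of $z$ in $uxy$, for some unit $u$. Extracting a square root, we may assume $u=1$.

Thus $(F,G)$ is locally the smooth pullback of one model over $\bA^r$, in which $\Lambda_\varphi$ is spanned by the $r$ vectors $z$. By Lemma \ref{reflect}, the coefficient we seek is $m_r\sgn(\Lambda_\varphi)$ for a constant $m_r$.

To find $m_r$ we twist the model. Let $\cO_j(1)$ be the hyperplane bundle of the $j$-th factor of $(\PP^1)^r$, with first Chern class $h_j$. Let $B$ be the total space of $\bigoplus\cO_j(4)$, with tautological sections $t_j$, and let $R_j=(z^2=t_j)\subset\cO_j(2)$. The coefficient of $z$ defines a form on
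\[
\bigoplus_j\cO_j(1)\otimes\cO_{R_j}=\bigoplus_j\bigl(\cO_j(1)\oplus\cO_j(-1)\bigr).
\]
The vectors $z$ span the Lagrangian subbundle $\bigoplus\cO_j(-1)$, which we declare positive. The locus $B\even$ is the zero section. Lemma \ref{reflect} now gives $\prod(-h_j)=m_r\prod(4h_j)$ in $A_*B$, where $\prod h_j\neq0$. Hence $m_r=(-\frac14)^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{euler} and proper pushforward, it suffices to prove that $\sqe(F)\cap[B]=(-\frac14)^r\sq[B]$ for a projective variety $B$ mapping to $\mgn(Y,\beta)$. A sufficiently ample line bundle on the total space of the curve over $B$ gives a morphism $B\to\cH$. So the admissible family is pulled back from some $U$. We pull back Proposition \ref{universal} to $B\times U$ and apply the Gysin map of the graph $B\to B\times U$, which exists because $U$ is smooth. This gives the required identity.
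\end{proof}

\section{Singular canonical curves}

In this section $k$ is a field abstractly isomorphic to $\CC$, and $\Delta=\spec k[[t]]$. The algebraic closure of $k((t))$ is again such a field. Differential forms on formal schemes are continuous.

\begin{defi}
Let $T$ be $\spec k$ or $\Delta$. A germ over $T$ is a Noetherian formal scheme $\cS$, formally smooth of relative dimension two over $T$, together with a relative two-form $\theta$. We require that the zero scheme $\cD$ of $\theta$ is a flat projective curve over $T$, and that its ideal $\cI$ is an ideal of definition.
\end{defi}

We write $K=\Omega^2_{\cS/T}$. By adjunction, $K|_\cD$ is a theta characteristic. The completion of $S$ along $D$ is a germ over $\CC$. Its deformations need not come from algebraic surfaces, so we must first define the localized cycle of a germ.

\subsection{Stable maps to a germ}

We fix $g$ and $n$. Let $\cD_j\subset\cS$ be defined by $\cI^j$, and let $Z$ be a connected component of the stack of nonconstant stable maps to the fibers of $\cD/T$. It is proper over $T$. We let $M$ be the direct limit of the corresponding components for the $\cD_j$, and $(\pi,f)$ the universal map.

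The ideal $J$ of $Z$ in $M$ is defined by the vanishing of $f^*\theta$. It is locally finitely generated, namely by the coefficients of $f^*\theta$ in the vector bundle $\pi_*f^*K(A)$, for a sufficiently ample divisor $A$. Where $J^j=0$, the map $f$ factors through $\cD_j$. So the substacks defined by the $J^j$ are of finite type and cofinal, and $M$ is a Noetherian formal Deligne-Mumford stack with ideal of definition $J$.

The perfect obstruction theory of stable maps \cite{BF} and the cosection of \cite[\S3.1]{KL} involve only infinitesimal neighborhoods of the image of a map. They are therefore defined for $M/T$. The cosection $\sigma:\Ob\to\cO_M$ sends a class $v\in H^1(f^*T_{\cS/T})$ to the trace of $\theta(v,df)\in H^1(\omega)$.

\begin{lemm}\label{defn}
The image of $\sigma$ is an ideal of definition of $M$.
\end{lemm}

\begin{proof}
Clearly $\sigma$ vanishes on $Z$. Suppose the lemma fails on a chart $\spf Q$. Then there is a complete discrete valuation ring over $Q$ on which $\sigma$ is zero, while $J$ generates a proper nonzero ideal. Over this ring the curve, the bundles $f^*K$ and $f^*T_{\cS/T}$, and the sections $f^*\theta$ and $df$ are algebraic by Grothendieck's existence theorem. By duality, $\sigma=0$ means $f^*\theta\otimes df=0$.

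After a finite base change, the components of the generic fiber are geometrically irreducible. On each of them either $f^*\theta=0$ or $df=0$. In the second case, $f$ contracts the connected special fiber of the closure of the component. As $K$ is trivial near the image point, $f^*\theta$ is then a constant function on the component. The second case cannot occur for all components, since $f$ is not constant. By connectedness $f^*\theta=0$, contradicting $J\neq0$.
\end{proof}

The next lemma is a form of Bloch's comparison between obstructions and periods \cite{Bl}.

\begin{lemm}\label{period}
There is an element $a$ of the maximal ideal of $\cO_T$ with the following property. Let $Q'\to Q$ be a square-zero extension of Artinian local $\cO_T$-algebras with residue field $k$. If $o$ is the obstruction to lifting a $Q$-point of $M$ to $Q'$, then $\sigma(o)=a$ in $Q'$.
\end{lemm}

\begin{proof}
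We may complete $\cS$ along $t=0$. The de Rham cohomology of the special fiber of $\cS$ is that of the curve $\cD_0$. This follows from \cite{Ha} and the formal Poincar\'e lemma, applied to the product with a projective space containing $\cD_0$. So its $H^2$ is spanned by the first Chern classes of finitely many line bundles $H_i$. These lift to $\cS$, because coherent sheaves on a curve have no $H^2$. By successive approximation in the \v Cech-de Rham complex,
\[
[\theta]=\sum a_i\,c_1(H_i),\qquad a_i\in\cO_T .
\]

Let $f:C\to\cS$ be the given $Q$-point. We cover $\cS$ by two affine opens $U_1,U_2$ that trivialize all the $H_i$ and that both contain the images of the nodes and of the contracted components. With $u_i$ the transition functions, the relation above reads
\[
\theta|_{U_\alpha}=d\lambda_\alpha,\qquad\lambda_2-\lambda_1=du-\sum a_i\,d\log u_i .
\]
We lift $C$ to $C'$ over $Q'$. We cover $C'$ by two affine opens, both containing the nodes, on which $f$ lifts to maps $f_\alpha$ into $U_\alpha$. The difference $v=f_2-f_1$ represents $o$. Cartan's formula gives
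\[
f_2^*\lambda_2-f_1^*\lambda_1=\theta(v,df)-\sum a_i\,d\log f_2^*u_i+d\bigl(f_2^*u+\lambda_1(v)\bigr).
\]
We apply the trace $H^1(\omega_{C'})\to Q'$, which is a sum of residues at smooth points. It kills the left side, which is a coboundary, and it kills the exact term. Up to a fixed sign convention, we obtain $\sigma(o)=\sum a_i\deg f^*H_i$. These degrees are constant on the special fiber of $Z$, which is connected. We call the sum $a$. Taking $Q'=Q=k$ shows that $a$ lies in the maximal ideal.
\end{proof}

We now construct an affine chart. The stack $Z$ is a quotient of a quasi-projective scheme by a linearized group action. So some vector bundle on $Z$ contains a quasi-projective open subscheme whose complement has arbitrarily large codimension in each fiber \cite{To}. By Jouanolou's trick, this subscheme carries a bundle of affine spaces with affine total space $Z'$. We thus have a smooth morphism $Z'\to Z$ such that pullback is injective on the Chow group of the special fiber, in the degree that concerns us.

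Since $Z'$ is affine, it lifts to a smooth morphism $M'=\spf Q\to M$. We write $Q=P/I$, where the regular ring $P$ is a completion of a polynomial ring over $\cO_T$. We add $\Omega_{M'/M}$ to the obstruction theory. As $M'$ is affine, the result is represented by a chain map
\[
[E'^\vee\to\Omega_{P/T}\otimes Q]\lra[I/I^2\to\Omega_{P/T}\otimes Q]
\]
that is the identity in degree zero. Here $E'$ is a vector bundle surjecting onto $\Ob$. The surjection $s:E'^\vee\to I/I^2$ represents the obstruction to lifting over $P/I^2$, and the virtual normal cone in $E'$ is the normal cone of $I$.

We lift $E'$, $s$ and $\sigma$ to $\spec P$. Then $s$ cuts out $I$. By Lemma \ref{period} and Krull's intersection theorem, $\sigma(s)-a\in I^2$ at every point of the special fiber. When $T=\Delta$ we invert an element congruent to $1$ modulo $t$, so that this holds everywhere; the special fiber is unchanged. Changing $\sigma$ by an element of $I\cdot E'^\vee$, we arrange that
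\begin{equation}\label{chart}
\sigma(s)=a\quad\text{in }P.
\end{equation}
By Lemma \ref{defn}, the zero locus of $(s,\sigma)$ is $Z'$ up to nilpotents.

\subsection{The localized cycle of a germ}

We need the class $\sqe(V,v)[W]$ when $W$ is a pure dimensional Noetherian scheme or formal stack and only $Z(v)$ is of finite type over a field. We define it to be $\sqe(V,\tau)[C_{Z(v)/W}]$, where $\tau$ is the tautological section on the normal cone, an isotropic cone of finite type in $V|_{Z(v)}$. It depends only on the completion of $W$ along $Z(v)$. By (E1), it is the usual class when $W$ is of finite type.

For schemes of finite type over a regular ring, passing to the normal cone commutes with intersection with Cartier divisors \cite[Theorem 2.4, \S20.1]{Fu}. The operator $\sqe(V,\tau)$ is built from a blow-up, Chern classes and pushforwards \cite[Definition 4.1]{KP}, so it commutes with specialization \cite[\S20.3]{Fu}. Together with (E1), this gives the following.
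\begin{itemize}
\item[(E4)] Let $W$ be of finite type over a regular ring. If $W$ is flat over $\Delta$ and $Z(v)$ is of finite type over $\Delta$, the class of the generic fiber specializes to that of the special fiber. If $W$ is flat over $\bA^1$ and $Z(v)\red$ is closed in $Z_1\times\bA^1$, with $Z_1$ of finite type, the fibers over $0$ and $1$ give the same class in $A_*Z_1$.
\end{itemize}

Now let $T=\spec k$, so that $a=0$. Resolving $f^*T_\cS$ by negative powers of a $\pi$-ample line bundle, we obtain a vector bundle $E$ on $M$ surjecting onto $\Ob$. Let $\mathfrak c\subset E$ be the virtual normal cone. By \eqref{chart}, the section $(\tau,\sigma)$ of $E\oplus E^\vee$ is isotropic on $\mathfrak c$. We define
\[
[M]\virt\loc=\sqe\bigl(E\oplus E^\vee,(\tau,\sigma)\bigr)[\mathfrak c]\in A_*Z .
\]
For the completion of an algebraic surface, this is the cycle of Kiem and Li, by (E3). It does not change when $\theta$ is multiplied by a nonzero constant, because the normal cone of $Z(\tau,\sigma)$ in $\mathfrak c$ is invariant under scaling each of the two summands.

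We claim that its pullback to $Z'$ is
\begin{equation}\label{chartclass}
\sqe\bigl(E'\oplus E'^\vee,(s,\sigma)\bigr)[\spec P].
\end{equation}
On the deformation of $\spec P$ to the normal cone of $I$, with parameter $\lambda$, the section $(s/\lambda,\sigma)$ is isotropic and vanishes along $Z'\times\bA^1$. So by (E4), \eqref{chartclass} is the class defined by the cone in $E'$. To compare $E'$ with $E$, we use the cone in $E\oplus E'$. On the affine $M'$, an automorphism of $E\oplus E'$ makes either summand map to zero in $\Ob$. The cone then becomes the product of this summand with the cone in the other one. The claim follows from (E2). It also shows that $[M]\virt\loc$ is independent of $E$.

\begin{prop}\label{special}
For a germ over $\Delta$, the localized cycle of the special fiber is the specialization of the localized cycle of the geometric generic fiber.
\end{prop}

\begin{proof}
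It suffices to prove this after pullback to $Z'$. We write $V=E'\oplus E'^\vee$ and $v=(s,\sigma)$. On each fiber, the pullback of the localized cycle is given by \eqref{chartclass}. If $a=0$, then $v$ is isotropic on $\spec P$ and the assertion is (E4).

Suppose that $a$ has finite order $e\geq1$ in $t$. Since $a\in I$, the generic fiber of $Z'$ is empty. We must show that $c=\sqe(V,v)[t=0]$ vanishes. We put $x=t$ and $y=-a/t$. By \eqref{chart}, $(v,x,y)$ is an isotropic section of $V\oplus\cO\oplus\cO^\vee$. Let $c'\in A_*Z'_0$ be the class it defines from $[\spec P]$.

On the deformation to the normal cone of $(x=0)$, we take the isotropic section $(v,x/\lambda,\lambda y)$. Its zero locus lies in $Z'_0\times\bA^1$. At $\lambda=0$ it is $(v,\tau,0)$ on the trivial line bundle over $(x=0)$. By (E4) and (E2),
\[
c'=\sqe(V,v)[x=0]=c .
\]
Exchanging $x$ and $y$ reverses the orientation, so the same argument gives
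\[
c'=-\sqe(V,v)[y=0]=-(e-1)c .
\]
Hence $ec=0$, and $c=0$.
\end{proof}

\subsection{Smoothing a germ}

\begin{prop}\label{smooth}
Let $(\cS_0,\theta)$ be a germ over $k$ whose curve $D$ is numerically connected, and let $H$ be an ample line bundle on $D$. Then $(\cS_0,\theta)$ is the special fiber of a germ over $\Delta$, to which $H$ lifts, whose geometric generic curve $D_\eta$ is numerically connected and satisfies the following.

\textup{(1)} If $D$ is reduced, $D_\eta$ is smooth.

\textup{(2)} Otherwise, $\deg_H(D_\eta-(D_\eta)\red)<\deg_H(D-D\red)$.
\end{prop}

\begin{proof}
Let $D'=D-D\red$, with ideal $\cI'$. We cover $\cS_0$ by affine opens $U_1$ and $U_2$ such that $U_1$ is dense, and such that on $U_2$ the curve $D\red$ is smooth with trivial normal and canonical bundles. We deform $\theta$ to $\theta+\eta_\alpha$ on $U_\alpha$, and reglue along $U_{12}=U_1\cap U_2$ by the exponential of a vector field $\xi$. Here $\eta_1,\eta_2,\xi$ are power series in $t$ without constant term. The forms glue if
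\begin{equation}\label{glue}
\exp(\xi)^*(\theta+\eta_2)-(\theta+\eta_1)=0 .
\end{equation}
The linear part of this equation is
\[
\delta(\eta_1,\eta_2,\xi)=\eta_2-\eta_1+d(\iota_\xi\theta)\in\Omega^2(U_{12}).
\]
The forms $\iota_\xi\theta$ fill up $\cI\Omega^1$. On each component of $U_{12}$, the functions are power series in a variable $y$ over a smooth affine curve, and $\cI=(y^m)$. Integrating in $y$ shows that $d(\cI\Omega^1)=\cI'\Omega^2$ on $U_{12}$. It follows that
\[
\operatorname{coker}\delta=H^1(K|_{D'}),\qquad\ker\delta\lra H^0(K|_{D'})\ \text{ is surjective}.
\]

If $D$ is reduced, we take $\eta_2=0$ and $\eta_1=t\eta$, where $\eta$ is nonzero at the singular points of $D$. We then solve \eqref{glue} for $\xi$ order by order.

If $D$ is not reduced, adjunction and numerical connectedness give
\[
h^0(K|_{D'})-h^1(K|_{D'})=\tfrac12\,D'\cdot(K-D')=\tfrac12\,D'\cdot D\red>0 .
\]
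We choose a subspace $N\subset\ker\delta$ mapping isomorphically onto $H^0(K|_{D'})$, and a complement to the image of $\delta$. Order by order, we construct a formal power series in $\nu\in N$, of the form $(\eta_1,\eta_2,\xi)=\nu+O(\nu^2)$, for which the left side of \eqref{glue} lies in this complement. There remain $h^1$ formal equations in $h^0>h^1$ variables. They vanish on a nonconstant formal arc through the origin. We thus obtain a solution
\[
(\eta_1,\eta_2,\xi)=t^e\nu+O(t^{e+1}),\qquad e\geq1,\quad0\neq\nu\in N .
\]

In both cases we have a formal surface over $\spf k[[t]]$ with a two-form $\theta_t$. The bundle $H$ lifts to it, since the obstructions lie in $H^2$. By Grothendieck's existence theorem, the zero schemes of the powers $\theta_t^j$ are the completions of flat projective curves $\cD_j$ over $\Delta$. Their direct limit $\cS$ is a Noetherian formal scheme, and $\theta_t$ is defined on it by the same theorem. The Jacobian criterion for formal smoothness holds on an open subset of $\cD=\cD_1$ containing the special fiber, hence everywhere. So $(\cS,\theta_t)$ is a germ.

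A decomposition of $D_\eta$ is defined after a finite base change. The closures of its two parts are flat Cartier divisors on the regular formal scheme $\cS$, so their intersection number can be computed on the special fiber. Hence $D_\eta$ is numerically connected.

In case (1), $\cD$ is regular by the choice of $\eta$, so $D_\eta$ is smooth.

In case (2), the section $\nu$ of $K|_{D'}$ is nonzero at the generic point of some component, because $D'$ has no embedded points. Let $m\geq2$ be the multiplicity of this component in $D$. The completed local ring of $\cS$ there is a power series ring in $y$ and $t$ over a field, and $\cD$ has equation
\[
y^m+t^eb(y)+O(t^{e+1}),\qquad y^{m-1}\nmid b .
\]
If the inequality in (2) failed, the special fiber of $\cD\red$ would be $D\red$. The equation would then be a unit times $(y-c(t))^m$, with $c(0)=0$. Uniqueness in the Weierstrass preparation theorem, applied modulo $t^e$, gives $c\equiv0\bmod t^e$. Then $(y-c)^m$ is divisible by $y^{m-1}$ modulo $t^{e+1}$. This forces $y^{m-1}\mid b$, a contradiction.
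\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We first consider a germ over $k$ whose curve $D$ is smooth. The deformation to the normal bundle of $D$, with the form $\theta/t^2$, completes to a germ over $\Delta$ with curve $D\times\Delta$. Its special fiber is the completion of the total space of $K|_D$, with the standard two-form. By Proposition \ref{special}, the localized cycle of the given germ equals that of this total space. So it is given by Theorem \ref{thm1}.

Now we start from the completion of $S$ along $D$, over $k_0=\CC$, and apply Proposition \ref{smooth} repeatedly. We obtain germs over $k_i[[t]]$ for $0\leq i<m$, where $k_{i+1}$ is the algebraic closure of $k_i((t))$. The geometric generic fiber of each is the special fiber of the next, and the last one has a smooth curve.

Triples consisting of a Gorenstein projective curve, a theta characteristic and an ample line bundle form an algebraic stack, locally of finite type over $\CC$. By Hensel's lemma, our arcs lift successively to a smooth atlas. We get points $y_i$ with values in $k_i$, each specializing to the previous one. Let $B$ be a resolution of singularities of the closure of $y_m$. The point $y_m$ lifts to $B$. By properness the arcs then lift one after another, starting from the last, after replacing $t$ by a root of $t$. So we may regard the $y_i$ as points of $B$.

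Let $\cD\to B$ be the family of curves. It is smooth over a dense open subset $B^\circ$. Over $B^\circ$ we apply $(-\frac14)^r\sq$ to the virtual cycle of the moduli of stable maps to the fibers, in every positive degree. We extend the result to a class $z$ on the moduli of stable maps to the fibers of $\cD/B$.

Since $B$ is smooth, $z$ has a Gysin restriction $z_y$ at each field-valued point $y$, and these restrictions are compatible with specialization along arcs \cite[\S20.3]{Fu}. By the first paragraph, $z_{y_m}$ is the localized cycle of the germ over $k_m$. By Proposition \ref{special} and descending induction, $z_{y_0}$ is the localized cycle of $S$, summed over all nonzero curve classes.

Finally, we take a smooth curve in $B$ through $y_0$ whose other points lie in $B^\circ$. Then $z_{y_0}$ is the specialization of the restriction of $z$ to the punctured curve. The curve does not depend on $g$ and $n$. Its smooth fibers are connected of genus $D^2+1$, and a limit of maps of degree $d$ to them has class $d[D]$. Separating the curve classes proves both assertions of the theorem.\qed

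\section{Remarks on the numerical invariants}

Let $S$ be a minimal surface of general type with $p_g>0$. The curves $D_t$ of Theorem \ref{thm2} have genus $K_S^2+1$. Mumford's argument \cite{Mu} applies to Gorenstein curves and gives $h^0(L_t)\equiv h^0(K_S|_D)$ modulo $2$. Moreover
\[
h^0(K_S|_D)=p_g-1+\dim\ker\bigl(\theta:H^1(\cO_S)\to H^1(K_S)\bigr)\equiv\chi(\cO_S)\mod 2,
\]
because the map is skew-symmetric for Serre duality. The cycle map commutes with specialization. So Theorems \ref{thm1} and \ref{thm2} give the identity in \cite[Conjecture 1.2]{KL}, with insertions carried over by $H^*(S)\to H^*(D)\to H^*(D_t)$.

The constant $-\frac14$ can be checked against \cite[\S4.3]{KL}, where the contribution of the branched double covers to the invariant $\langle\tau_1(\mathrm{pt})\rangle$ is found by a study of hyperelliptic curves. Here $r=1$. A branched double cover has a square root only when its two branch points coincide. It is then an \'etale double cover $u$ with the two points of one fiber glued, and its sign is $(-1)^{h^0(u^*L)}$. Each $u$ gives a reduced one-parameter family of such maps, on which $\tau_1(\mathrm{pt})$ has degree one. Theorem \ref{thm1} gives the contribution
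\[
-\frac14\sum_u(-1)^{h^0(u^*L)}=-(-1)^{h^0(L)}\,2^{h-2},
\]
in agreement with \cite{KL}.

For an arbitrary surface, Theorem \ref{thm2} applies to a neighborhood of each connected component of the canonical divisor that is numerically connected, and in particular to each reduced one. It does not cover the other components, such as those coming from the fibers of multiplicity at least three of an elliptic surface. There $D'\cdot D\red=0$, and the count in the proof of Proposition \ref{smooth} produces no deformation.

\begin{thebibliography}{99}

\bibitem{AJ} D. Abramovich and T. Jarvis, \textit{Moduli of twisted spin curves.} Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem{BF} K. Behrend and B. Fantechi, \textit{The intrinsic normal cone.} Invent. Math. \textbf{128} (1997).

\bibitem{Bl} S. Bloch, \textit{Semi-regularity and de Rham cohomology.} Invent. Math. \textbf{17} (1972).

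\bibitem{Bo} E. Bombieri, \textit{Canonical models of surfaces of general type.} Publ. Math. IH\'ES \textbf{42} (1973).

\bibitem{CKL} H.-L. Chang, Y.-H. Kiem and J. Li, \textit{Torus localization and wall crossing for cosection localized virtual cycles.} arXiv:1502.00078.

\bibitem{EG} D. Edidin and W. Graham, \textit{Characteristic classes and quadric bundles.} Duke Math. J. \textbf{78} (1995).

\bibitem{EOP} A. Eskin, A. Okounkov and R. Pandharipande, \textit{The theta characteristic of a branched covering.} Adv. Math. \textbf{217} (2008).

\bibitem{Fu} W. Fulton, \textit{Intersection theory.} Second edition, Springer, 1998.

\bibitem{GKLS} A. Giacchetto, R. Kramer, D. Lewa\'nski and A. Sauvaget, \textit{The spin Gromov-Witten/Hurwitz correspondence for $\PP^1$.} arXiv:2208.03259.

\bibitem{Ha} R. Hartshorne, \textit{On the de Rham cohomology of algebraic varieties.} Publ. Math. IH\'ES \textbf{45} (1975).

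\bibitem{JKV} T. Jarvis, T. Kimura and A. Vaintrob, \textit{Stable spin maps, Gromov-Witten invariants, and quantum cohomology.} arXiv:math/0012210.

\bibitem{KL} Y.-H. Kiem and J. Li, \textit{Gromov-Witten invariants of varieties with holomorphic 2-forms.} arXiv:0707.2986.

\bibitem{KL2} Y.-H. Kiem and J. Li, \textit{Localizing virtual cycles by cosections.} J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem{KL3} Y.-H. Kiem and J. Li, \textit{Low degree GW invariants of spin surfaces.} Pure Appl. Math. Q. \textbf{7} (2011); \textit{Low degree GW invariants of surfaces II.} Sci. China Math. \textbf{54} (2011).

\bibitem{KP} Y.-H. Kiem and H. Park, \textit{Localizing virtual cycles for Donaldson-Thomas invariants of Calabi-Yau 4-folds.} arXiv:2012.13167.

\bibitem{KP2} Y.-H. Kiem and H. Park, \textit{Cosection localization via shifted symplectic geometry.} arXiv:2504.19542.

\bibitem{Kr} A. Kresch, \textit{Cycle groups for Artin stacks.} Invent. Math. \textbf{138} (1999).

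\bibitem{Lee1} J. Lee, \textit{Sum formulas for local Gromov-Witten invariants of spin curves.} arXiv:1205.1487.

\bibitem{Lee2} J. Lee, \textit{A square root of Hurwitz numbers.} Manuscripta Math. \textbf{162} (2020).

\bibitem{LP1} J. Lee and T. Parker, \textit{A structure theorem for the Gromov-Witten invariants of K\"ahler surfaces.} arXiv:math/0610570.

\bibitem{LP2} J. Lee and T. Parker, \textit{An obstruction bundle relating Gromov-Witten invariants of curves and K\"ahler surfaces.} arXiv:0909.3610.

\bibitem{Ma} C. Manolache, \textit{Virtual pull-backs.} J. Algebraic Geom. \textbf{21} (2012).

\bibitem{MP} D. Maulik and R. Pandharipande, \textit{New calculations in Gromov-Witten theory.} arXiv:math/0601395.

\bibitem{Mu} D. Mumford, \textit{Theta characteristics of an algebraic curve.} Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

\bibitem{OT} J. Oh and R. P. Thomas, \textit{Counting sheaves on Calabi-Yau 4-folds, I.} arXiv:2009.05542.

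\bibitem{Po} A. Polishchuk, \textit{Witten's top Chern class on the moduli space of higher spin curves.} In: Frobenius manifolds, Vieweg, 2004.

\bibitem{PV} A. Polishchuk and A. Vaintrob, \textit{Algebraic construction of Witten's top Chern class.} Contemp. Math. \textbf{276} (2001).

\bibitem{To} B. Totaro, \textit{The Chow ring of a classifying space.} Proc. Sympos. Pure Math. \textbf{67} (1999).

\bibitem{We} R. Webb, \textit{The moduli of sections has a canonical obstruction theory.} Forum Math. Sigma \textbf{10} (2022).

\end{thebibliography}

\end{document}
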